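# The quaternionic contact Yamabe problem: uniformization and positive mass in rank one

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Yamabe functional of every closed quaternionic contact (qc) manifold has a minimizer. We also prove that its Yamabe constant equals that of the 3-Sasakian sphere only if the manifold is qc conformal to the sphere. The open case was that of locally spherical manifolds. We settle it by proving an analogue of the Schoen–Yau theorem: if the Yamabe constant is nonnegative, then the developing map is injective. This leads to a proof of the qc positive mass conjecture of Shi and Wang and to a solution of their uniformization problem. The same proof applies to octonionic contact manifolds and to CR manifolds of dimension at least five. For five-dimensional CR manifolds it removes the extra hypotheses of the earlier positive mass theorems.

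## 1. Introduction

Ivanov, Petkov and Vassilev [IPV] showed that, in dimensions greater than seven, the 3-Sasakian sphere is the only extremal in the Lichnerowicz estimate for the qc sub-Laplacian. Their last step is a Liouville theorem, which gives every locally spherical qc manifold a developing map to the sphere. We prove that this map is injective for closed manifolds of nonnegative scalar curvature. From this we deduce the conformally invariant sphere theorem and complete the solution of the qc Yamabe problem.

We treat three geometries together. Each is modelled on the boundary $S$ of a hyperbolic space $X$ over $\mathbb F=\mathbb C,\mathbb H$ or $\mathbb O$, with automorphism group $\mathbf G$ and homogeneous dimension $Q$.

| geometry | $S$ | $\mathbf G$ | $Q$ |
|---|---|---|---|
| strictly pseudoconvex CR | $S^{2n+1}$ | $PU(n+1,1)$ | $2n+2$ |
| quaternionic contact | $S^{4n+3}$ | $PSp(n+1,1)$ | $4n+6$ |
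| octonionic contact | $S^{15}$ | $F_{4(-20)}$ | $22$ |

The last two were introduced by Biquard [Bi]. As in [IPV, IP], seven-dimensional qc structures are assumed integrable in the sense of Duchemin [D], so that the Biquard connection exists. All manifolds are connected. Put

$$a=\frac{Q-2}{2},\qquad p=\frac{Q+2}{Q-2},\qquad 2^*=p+1 .$$

A *metric* means a metric $g$ on the horizontal bundle $H$ in the given conformal class. It determines a volume $dV$, a nonnegative sub-Laplacian $\Delta$, and the conformal sub-Laplacian $L=\Delta+R$. Here $R$ is a fixed positive multiple of the scalar curvature of the Tanaka–Webster or Biquard connection. The Yamabe constant of a closed manifold $M$ is

$$Y(M)=\inf_{0\ne u\in C^\infty(M)}\frac{E(u)}{\|u\|_{2^*}^2},\qquad E(u)=\int_M\big(|\nabla u|^2+Ru^2\big)\,dV,$$

where $\nabla$ is the horizontal gradient. A positive minimizer $u$ gives a metric $u^{2/a}g$ of constant scalar curvature.

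We call $M$ *spherical* if it is locally equivalent to $S$. Local equivalences of $S$ are restrictions of elements of $\mathbf G$; see [CM], [IPV, Theorem 1.4] and [SW2]. Thus a spherical manifold has a developing map $\Phi:\widetilde M\to S$ on its universal cover. Every octonionic contact manifold is spherical [Bi, SW2].

### Previous results

*The qc case.* W. Wang [W2] proved that $Y(M)\le Y(S)$, and that a minimizer exists if the inequality is strict. Ivanov, Minchev and Vassilev solved the problem on the sphere and on 3-Sasakian manifolds [IMV1, IMV2, IMV3]. Ivanov and Petkov [IP] proved that $Y(M)<Y(S)$ if $M$ is not spherical. For spherical $M$ with $Y(M)>0$, Shi and Wang [SW1] stated a positive mass conjecture. They also posed the problem of showing that every such $M$ comes from a convex cocompact group. They stated the octonionic positive mass conjecture in [SW2].

*The CR case.* Jerison and Lee proved the same existence criterion [JL1]. They proved the strict inequality for non-spherical manifolds of dimension at least five [JL3]. On spherical manifolds, Gamara and Yacoub [GY] found solutions of the Yamabe equation that need not be minimizers.

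For spherical $M$ with $Y(M)>0$, Cheng, Chiu and Yang [CCY] proved injectivity of $\Phi$ and positivity of the mass in dimensions at least seven. In dimension five they needed an integrability hypothesis on the Green function of $\widetilde M$. Cheng and Chiu [CC] proved positivity of the mass in dimension five for spin manifolds. The recent survey [Ch] records the five-dimensional case as incomplete.

### New results

**Theorem A (Yamabe problem and sphere theorem).** *Let $M$ be a closed qc manifold of any dimension $4n+3\ge7$. Then $Y(M)\le Y(S)$, with equality if and only if $M$ is conformally equivalent to the standard sphere. The infimum $Y(M)$ is attained by a smooth positive function. In particular, the conformal class contains a metric of constant scalar curvature.*

*The same holds for closed octonionic contact manifolds, and for closed strictly pseudoconvex CR manifolds of dimension at least five.*

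Normalize $X$ to have sectional curvatures with range $[-4,-1]$, and fix $o\in X$. For a discrete group $\Gamma\subset\mathbf G$, let $\Lambda(\Gamma)$ be its limit set and $\Omega(\Gamma)=S\setminus\Lambda(\Gamma)$. Let $\delta(\Gamma)$ be the exponent of convergence of $\sum_\gamma e^{-r\,d(o,\gamma o)}$. The group is *convex cocompact* if it acts cocompactly on the union of the geodesics joining its limit points and does not have exactly one limit point. Finite groups are included, with $\delta=0$.

**Theorem B (uniformization).** *Let $M$ be closed and spherical, with $Q\ge6$.*

1. *If $Y(M)\ge0$, then the developing map is injective.*
2. *$Y(M)>0$ if and only if $M\cong\Omega(\Gamma)/\Gamma$, where $\Gamma\subset\mathbf G$ is convex cocompact, acts freely on $\Omega(\Gamma)$, and has $\delta(\Gamma)<(Q-2)/2$.*

The "if" direction in part 2 is known [Na, W1, SW1, SW2].

Suppose $M$ is spherical and $Y(M)>0$. Near $x\in M$, take a conformal chart into the Heisenberg group $N$ over $\mathbb F$, and a metric that is flat in this chart. The Green function of $L$ has an expansion

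$$G_M(x,y)=c_N|x^{-1}y|^{2-Q}+A(x)+O(|x^{-1}y|),$$

where $|\cdot|$ is the gauge norm. The number $A(x)$ is the *mass*. Inverting the chart at $x$ shows that it is a positive multiple of the mass in [SW1, SW2].

**Theorem C (positive mass).** *Let $M$ be closed and spherical, with $Q\ge6$ and $Y(M)>0$. Then $A(x)\ge0$ for every $x$. If $A(x)=0$ at one point, then $M$ is conformally equivalent to the standard sphere.*

The condition $Q\ge6$ excludes only three-dimensional CR manifolds, for which Theorems A and B(1) are false (Section 6). The results on spherical manifolds are new in the qc and octonionic cases, and are new without extra hypotheses for five-dimensional CR manifolds. For non-spherical manifolds, Theorem A rests on [IP, W2, JL1, JL3].

### The method

Following Schoen and Yau [SY], we compare the Green function $G$ of $\widetilde M$ with the pull-back $\overline G$ of the Green function of $S$. They apply a Bochner formula to $G/\overline G$. Sub-Riemannian Bochner formulas contain vertical terms of no definite sign, and controlling these is the main difficulty in [CCY].

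We use no Bochner formula. The Lie algebra of $\mathbf G$ acts on $\widetilde M$ by vector fields, which may be incomplete. Consider a fundamental domain on which the holonomy contracts by a factor $s\le 1$. There these fields have size $O(s^{-2})$, while Green potentials have size $O(s^{a})$. Since $a\ge2$, the derivative of a potential along such a field is bounded. The maximum principle then shows that $G$ is invariant under the whole Lie algebra. As $\mathbf G$ is transitive on pairs of distinct points of $S$, this forces $G=\overline G$, and injectivity follows.

## 2. Preliminaries

If $\hat g=\mu^2g$, then

$$dV_{\hat g}=\mu^Q\,dV_g,\qquad L_g(\mu^au)=\mu^{a+2}L_{\hat g}u. \tag{2.1}$$

On a closed manifold, the first eigenfunction of $L$ gives a metric for which $R$ everywhere has the sign of $Y(M)$. For these facts see [JL1, SW1, SW2].

### The model

We use the following standard facts. For (M1)–(M4) see [CDKR, Cor, Ka, JL1, SW1, SW2].

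**(M1)** The group $\mathbf G$ acts conformally on $S$, and transitively on ordered pairs of distinct points. The stabilizer $\mathbf K$ of $o$ preserves the standard metric $g_0$. This metric has $R=c_0$, a positive constant. Write $L_0$, $dV_0$ and $V$ for its conformal sub-Laplacian, volume element and total volume. For $h\in\mathbf G$ define $|h'|$ by $h^*g_0=|h'|^2g_0$.

**(M2)** The Cayley transform identifies $S\setminus\{\infty\}$ with $N=\mathbb F^n\times\operatorname{Im}\mathbb F$, where $n=1$ if $\mathbb F=\mathbb O$. The left-invariant metric $g_N$ has $R=0$. For $z=(q,\omega)$ put $|z|=(|q|^4+|\omega|^2)^{1/4}$. Then

$$g_0=\rho^2g_N,\qquad \rho(z)=\rho(0)\big((1+|q|^2)^2+|\omega|^2\big)^{-1/2}\asymp(1+|z|)^{-2}.$$

The stabilizer of $\infty$ acts on $N$ by similarities. It contains the left translations and the dilations $\sigma_s(q,\omega)=(sq,s^2\omega)$, which satisfy $\sigma_s^*g_N=s^2g_N$.

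**(M3)** Each $h\in\mathbf G$ has a Cartan decomposition

$$h=k\sigma_sl,\qquad k,l\in\mathbf K,\qquad s=s(h):=e^{-d(o,ho)}\le1 .$$

On the Lie algebra $\mathfrak g$ of $\mathbf G$, the map $\operatorname{Ad}(\sigma_s)$ is diagonalizable with eigenvalues $s^j$, $-2\le j\le2$. The eigenspace for $j=2$ is the centre of the Lie algebra of $N$. Also

$$|h'|(\zeta)=e^{-\beta_\zeta(h^{-1}o)},$$

where $\beta_\zeta$ is the Busemann function that vanishes at $o$ and decreases towards $\zeta$. In particular $|h'|\ge s(h)$.

**(M4)** The Green function $G_0$ of $L_0$ is smooth and positive off the diagonal, and tends to $+\infty$ at the diagonal. It satisfies

$$|h'|(\zeta)^a\,|h'|(\zeta')^a\,G_0(h\zeta,h\zeta')=G_0(\zeta,\zeta'), \tag{2.2}$$

$$\rho(z)^a\rho(w)^aG_0(z,w)=G_N(z,w):=c_N|z^{-1}w|^{2-Q}. \tag{2.3}$$

**(M5)** Constants minimize the Yamabe functional on $S$, so $Y(S)=c_0V^{2/Q}$. This is the sharp Folland–Stein inequality, proved in [JL2], [IMV2] and [CLZ] in the three cases.

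**Lemma 2.1.** *There is a constant $C$ such that, for all $h\in\mathbf G$,*

$$\|\operatorname{Ad}(h^{-1})\|\le C\,s(h)^{-2},\qquad \int_S|h'|^a\,dV_0\le C\,s(h)^a .$$

*Proof.* Since $\mathbf K$ is compact and preserves $g_0$, we may take $h=\sigma_s$. The first bound follows from (M3). By (M2),

$$|\sigma_s'|(z)=s\,\frac{\rho(\sigma_sz)}{\rho(z)}\le s\,\frac{\rho(0)}{\rho(z)}. \tag{2.4}$$

Hence the integral is at most $s^a\rho(0)^a\int_N\rho^{Q-a}\,dV_N$. The last integral is finite because $\rho^{Q-a}\asymp(1+|z|)^{-Q-2}$. ∎

### Local analysis

For constant $\varepsilon$, the operator $P=L+\varepsilon$ satisfies Hörmander's bracket condition. So does $P=L_x+L_y$ on a product. These operators are therefore hypoelliptic [Hö]. By the closed graph theorem, if $F$ is a compact subset of an open set $U$, then

$$Pu=0\text{ on }U\quad\Longrightarrow\quad\|u\|_{C^k(F)}\le C\,\|u\|_{L^1(U)}, \tag{2.5}$$

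with $C$ independent of $u$. The $C^k$ norm here includes derivatives in all directions, not only horizontal ones. We also use Bony's strong maximum principle [Bo].

## 3. Injectivity of the developing map

In this section $M$ is closed and spherical, $Q\ge6$ and $Y(M)\ge0$. Thus $a\ge2$. Choose $g$ with either $R>0$ or $R\equiv0$, and lift it to $\widetilde M$.

Let $\Gamma$ be the deck group, and fix a compact set $F\subset\widetilde M$ with $\Gamma F=\widetilde M$. For $\gamma\in\Gamma$ let $h_\gamma\in\mathbf G$ be its holonomy, so that $\Phi\circ\gamma=h_\gamma\circ\Phi$. Put $s_\gamma=s(h_\gamma)$. We do not assume that the holonomy is discrete or faithful.

Define $\lambda>0$ by $\Phi^*g_0=\lambda^2g$. Then

$$L\lambda^a=c_0\lambda^{a+2},\qquad \lambda\circ\gamma=(|h_\gamma'|\circ\Phi)\,\lambda . \tag{3.1}$$

By (M3), there is a constant $C$ independent of $\gamma$ such that

$$s_\gamma\le C\min(1,\lambda)\quad\text{on }\gamma F. \tag{3.2}$$

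Each $\xi\in\mathfrak g$ defines a vector field on $S$. We pull it back by the local diffeomorphism $\Phi$ and denote the result again by $\xi$. Taking divergences with respect to $dV$, put

$$D_\xi=\xi+\frac aQ\operatorname{div}\xi,\qquad D'_\xi=\xi+\frac{a+2}Q\operatorname{div}\xi .$$

Since $Q=2a+2$, the formal adjoint of $D_\xi$ is $-D'_\xi$.

The local flow $\varphi_t$ of $\xi$ satisfies $\varphi_t^*g=\mu_t^2g$, where $\partial_t\mu_t|_{t=0}=\frac1Q\operatorname{div}\xi$. By (2.1), $L(\mu_t^a\,u\circ\varphi_t)=\mu_t^{a+2}\,(Lu)\circ\varphi_t$. Differentiating at $t=0$ gives

$$LD_\xi=D'_\xi L. \tag{3.3}$$

Deck transformations preserve $dV$ and act on our vector fields through the adjoint representation. Hence

$$(D_\xi u)\circ\gamma=D_{\operatorname{Ad}(h_\gamma^{-1})\xi}\,(u\circ\gamma). \tag{3.4}$$

### 3.1. A maximum principle

Part (a) of the next lemma is a version of Omori's maximum principle.

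**Lemma 3.1.** *Let $w\in C^\infty(\widetilde M)$ with $m=\sup w<\infty$.*

(a) *There are points $x_j$ with $w(x_j)\to m$ and $\liminf\Delta w(x_j)\ge0$.*

(b) *If $\varepsilon\ge0$, $R+\varepsilon>0$ and $(L+\varepsilon)w\le0$, then $w\le0$.*

(c) *If $Lw\le0$ and $m>0$, then there are points $x_j$ with $w(x_j)\to m$ and $\lambda(x_j)\to0$.*

*Proof.* (a) Let $|\gamma|$ be a word length on the finitely generated group $\Gamma$. Choose $0\le\chi\in C_c^\infty(\widetilde M)$ with $\sum_\gamma\chi\circ\gamma^{-1}=1$, and set $b=\sum_\gamma|\gamma|\,\chi\circ\gamma^{-1}\ge0$. For $x$ near $F$,

$$b(\gamma x)-|\gamma|=\sum_{\alpha\in\Gamma}\big(|\gamma\alpha|-|\gamma|\big)\,\chi(\alpha^{-1}x).$$

Only a fixed finite set of $\alpha$ contributes, and the coefficients are bounded by $|\alpha|$. So $b$ is proper and $\Delta b$ is bounded. Let $x_j$ be a maximum point of $w-b/j$. Then $w(x_j)\to m$ and $\Delta w(x_j)\ge\Delta b(x_j)/j$.

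(b) If $m>0$, then (a) gives $\liminf(L+\varepsilon)w(x_j)\ge m\min_M(R+\varepsilon)>0$, a contradiction.

(c) For $t>0$ let $w_t=w-t\lambda^a$ and $m_t=\sup w_t$. Then $m_t\to m$ as $t\to0$. Fix $t$ with $m_t>0$ and apply (a) to $w_t$. Along the resulting sequence, $\liminf Lw_t\ge0$, because $R\ge0$. On the other hand, $Lw_t\le-tc_0\lambda^{a+2}$ by (3.1). So $\lambda\to0$ along this sequence, while $\liminf w\ge m_t$. Let $t\to0$ and take a diagonal sequence. ∎

### 3.2. The main estimate

Call $u\in C^\infty(\widetilde M)$ *admissible* if $Lu$ has compact support and $|u|\le C\lambda^a$ for some $C$.

**Lemma 3.2.** *Let $u$ be admissible, $\xi\in\mathfrak g$, $k\ge1$, and let $F'\subset\widetilde M$ be compact. There is a constant $C$ such that, for all $\gamma\in\Gamma$,*

$$\|u\circ\gamma\|_{C^k(F')}\le Cs_\gamma^{\,a},\qquad \sup_{\gamma F'}|D_\xi u|\le Cs_\gamma^{\,a-2}. \tag{3.5}$$

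*Consequently, on all of $\widetilde M$,*

$$|u|\le C\min(1,\lambda)^a,\qquad|D_\xi u|\le C\min(1,\lambda)^{a-2}. \tag{3.6}$$

*Proof.* Let $U\supset F'$ be open and relatively compact. It is covered by finitely many sets on which $\Phi$ is injective, and $\lambda$ lies between positive constants on $U$. By (3.1) and Lemma 2.1,

$$\int_U|u\circ\gamma|\,dV\le C\int_U(|h_\gamma'|\circ\Phi)^a\,dV\le C\int_S|h'_\gamma|^a\,dV_0\le Cs_\gamma^{\,a}.$$

For all but finitely many $\gamma$, the set $\gamma U$ misses the support of $Lu$, so $L(u\circ\gamma)=0$ on $U$. For these $\gamma$, the first bound in (3.5) follows from (2.5). The remaining $\gamma$ are absorbed into the constant.

The operator $D_\xi$ has order one and depends linearly on $\xi$ in the finite-dimensional space $\mathfrak g$. So (3.4) and Lemma 2.1 give

$$\sup_{\gamma F'}|D_\xi u|\le C\,\|\operatorname{Ad}(h_\gamma^{-1})\xi\|\,\|u\circ\gamma\|_{C^1(F')}\le Cs_\gamma^{-2}s_\gamma^{\,a}.$$

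Finally, (3.6) follows from (3.5) with $F'=F$, from (3.2), and from $a\ge2$. ∎

### 3.3. The Green operator

**Lemma 3.3.** *For each $f\in C_c^\infty(\widetilde M)$ there is a unique admissible function $Tf$ with $LTf=f$. The operator $T$ is linear, $TLf=f$, and*

$$|Tf|\le C_f\,\lambda^a,\qquad C_f=c_0^{-1}\sup\big(|f|\lambda^{-a-2}\big).$$

*Proof.* The difference $w$ of two admissible solutions satisfies $Lw=0$ and, by (3.6), $|w|\le C\min(1,\lambda)^a$. Lemma 3.1(c), applied to $\pm w$, gives $w=0$. This proves uniqueness.

For existence, let $\varepsilon>0$. The Lax–Milgram theorem gives $u_\varepsilon\in L^2(\widetilde M)$ with $(L+\varepsilon)u_\varepsilon=f$. This function is smooth. It is bounded, by (2.5) applied to its translates $u_\varepsilon\circ\gamma$. By (3.1),

$$(L+\varepsilon)(\pm u_\varepsilon-C_f\lambda^a)\le0 .$$

Lemma 3.1(b) gives $|u_\varepsilon|\le C_f\lambda^a$. Along a sequence $\varepsilon\to0$, the functions $u_\varepsilon$ converge weakly in $L^2_{\rm loc}$ to a solution of $Lu=f$ with the same bound. It is smooth by hypoellipticity.

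Linearity and $TLf=f$ follow from uniqueness. ∎

**Proposition 3.4.** *For all $\xi\in\mathfrak g$ and $f\in C_c^\infty(\widetilde M)$, we have $D_\xi Tf=TD'_\xi f$.*

*Proof.* Let $w=D_\xi Tf-TD'_\xi f$. By (3.3) and (3.6),

$$Lw=0,\qquad|w|\le C\min(1,\lambda)^{a-2}.$$

In particular $w$ is bounded. If $R>0$, then $w=0$ by Lemma 3.1(b). If $a>2$, then $w=0$ by Lemma 3.1(c).

The remaining case is $R\equiv0$ and $a=2$. It is not needed for Theorems A and C, and we treat it in Section 3.5. ∎

### 3.4. Proof of Theorem B(1)

By the bound in Lemma 3.3, $T$ has a Schwartz kernel $G$ on $\widetilde M\times\widetilde M$. The identities $LT=TL=\mathrm{id}$ give $(L_x+L_y)G=0$ off the diagonal. Hence **$G$ is smooth off the diagonal.** Since the adjoint of $D_\xi$ is $-D'_\xi$, Proposition 3.4 says that

$$(D_\xi^x+D_\xi^y)\,G=0\qquad\text{for all }\xi\in\mathfrak g. \tag{3.7}$$

Define

$$W=\{(x,y):\Phi(x)\ne\Phi(y)\},\qquad \overline G(x,y)=\lambda(x)^a\lambda(y)^a\,G_0(\Phi x,\Phi y)\quad\text{on }W.$$

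The complement of $W$ is a closed submanifold of codimension $\dim S\ge2$. So $W$ is connected and dense.

Let $D^0_\xi$ be the operator $D_\xi$ of $(S,g_0)$. Since $\Phi^*dV_0=\lambda^Q\,dV$, we have

$$D_\xi(\lambda^a\,\phi\circ\Phi)=\lambda^a\,(D^0_\xi\phi)\circ\Phi$$

for functions $\phi$ on $S$. Differentiating (2.2) in $h$ therefore shows that $\overline G$ also satisfies (3.7). Thus on $W$,

$$(\xi^x+\xi^y)\,(G/\overline G)=0\qquad\text{for all }\xi\in\mathfrak g .$$

By (M1), the vector fields $\xi^x+\xi^y$ span the tangent space at every point of $W$. Hence $G=c\,\overline G$ on $W$ for a constant $c$.

We claim that $c=1$. Take a small open ball $B\subset\widetilde M$ on which $\Phi$ is injective, a point $\zeta\notin\Phi(B)$, and a nonzero $f\ge0$ in $C_c^\infty(B)$. On $B$ set

$$\bar u(x)=\int_B\overline G(x,y)f(y)\,dV(y),\qquad \phi(x)=\lambda(x)^aG_0(\Phi x,\zeta).$$

By (2.1), $L\bar u=f$ and $L\phi=0$ on $B$. The function $Tf-c\bar u$ vanishes on $B\setminus\operatorname{supp}f$, so it has compact support in $B$. Therefore

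$$(1-c)\int_Bf\phi\,dV=\int_B\phi\,L(Tf-c\bar u)\,dV=0 .$$

As $\phi>0$, we get $c=1$.

Now suppose that $x\ne y$ and $\Phi(x)=\Phi(y)$. Then $G$ is bounded near $(x,y)$. But $\overline G\to\infty$ as we approach $(x,y)$ within $W$. This contradicts $G=\overline G$. So $\Phi$ is injective. ∎

### 3.5. The remaining case of Proposition 3.4

Here $R\equiv0$ and $a=2$, so $M$ is a five-dimensional CR manifold. Let $\theta$ be the contact form corresponding to $g$. Put $u=Tf$, and suppose that $w=D_\xi u-TD'_\xi f$ is not zero. Changing the sign of $f$ if necessary, assume that $m=\sup w>0$.

By Lemma 3.1(c) and (3.2), there are $x_j\in F$ and $\gamma_j\in\Gamma$ with $w(\gamma_jx_j)\to m$ and $s_j:=s_{\gamma_j}\to0$. Write $h_{\gamma_j}=k_j\sigma_{s_j}l_j$. After passing to a subsequence, we have the following limits.

* The $k_j$ converge, and $l_j\to l$ in $\mathbf K$.
* By (2.5), $w\circ\gamma_j$ converges locally smoothly to a solution of $\Delta w_\infty=0$ that attains its supremum $m$. By the strong maximum principle, $w_\infty\equiv m$.
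* By (3.5), $s_j^{-2}\,u\circ\gamma_j\to u_\infty$ and $(TD'_\xi f)\circ\gamma_j\to0$, locally smoothly.
* By (M3), $s_j^2\operatorname{Ad}(h_{\gamma_j}^{-1})\xi\to\xi_\infty$, where $\operatorname{Ad}(l)\xi_\infty$ lies in the centre of the Lie algebra of $N$.

Passing to the limit in (3.4), we get

$$D_{\xi_\infty}u_\infty\equiv m. \tag{3.8}$$

Let $\zeta=l^{-1}(\infty)$. In the Cayley chart $l\circ\Phi$, the field $\xi_\infty$ is a constant multiple of $\partial_\omega$, and it is nonzero by (3.8). Its flow on $S$ fixes $\zeta$, with conformal factor $1$ at that point. So $\xi_\infty$ and its divergence vanish on $\Phi^{-1}(\zeta)$. By (3.8), $\zeta$ must lie in the compact, holonomy-invariant set $\Sigma=S\setminus\Phi(\widetilde M)$.

We can therefore define $\mu=\lambda/(\rho\circ l\circ\Phi)$ on all of $\widetilde M$. It satisfies $(l\circ\Phi)^*g_N=\mu^2g$. From $|u|\le C\lambda^2$, (3.1) and (2.4), we get $|u_\infty|\le C\mu^2$. So $v=u_\infty/\mu^2$ is bounded. Since $\xi_\infty$ preserves the flat volume, (3.8) reads

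$$\mu^2\xi_\infty v=m. \tag{3.9}$$

We show that the vector field $\mu^2\xi_\infty$ is complete. For $\zeta'\in\Sigma$, let $Z_{\zeta'}$ be the pull-back of $\partial_\omega$ from a Cayley chart with pole $\zeta'$, and put $\eta_{\zeta'}=Z_{\zeta'}/\theta(Z_{\zeta'})$. This field does not depend on the choice of such a chart. It depends continuously on $\zeta'$, and $\gamma_*\eta_{\zeta'}=\eta_{h_\gamma\zeta'}$.

Since $F\times\Sigma$ is compact, $\eta_\zeta$ is bounded with respect to a Riemannian metric lifted from $M$. Hence it is complete. The flat contact form is $\mu^2\theta$, and it is constant on $\partial_\omega$. So $\mu^2\xi_\infty$ is a constant multiple of $\eta_\zeta$, and is complete too.

By (3.9), the bounded function $v$ grows linearly along complete flow lines. This is a contradiction. ∎

## 4. Positive mass and convex cocompactness

Assume now that $Y(M)>0$ and $R>0$. By Theorem B(1), we may identify $\widetilde M$ with an open set $\Omega\subset S$. The holonomy is then faithful. Its image acts properly discontinuously on $\Omega$, so it is discrete. We regard $\Gamma$ as a subgroup of $\mathbf G$ and write $\pi:\Omega\to M=\Omega/\Gamma$.

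**Proposition 4.1.** *For $\pi x\ne\pi y$,*

$$G_M(\pi x,\pi y)=\sum_{\gamma\in\Gamma}\overline G(x,\gamma y). \tag{4.1}$$

*Near each point of $\Omega\times\Omega$, the series converges in $C^\infty$ once any term singular at that point is omitted.*

*Proof.* For $f\in C_c^\infty(\Omega)$, the function

$$\int_\Omega\overline G(\cdot,y)f(y)\,dV(y)=\lambda^aL_0^{-1}(\lambda^{-a-2}f)$$

is admissible and solves $Lu=f$. So it equals $Tf$. Also $\overline G(\gamma x,\gamma y)=\overline G(x,y)$, by (2.2) and (3.1).

Let $f\ge0$. Regard $f_M=\sum_\gamma f\circ\gamma^{-1}$ as a function on $M$, and let $u$ be the lift of $L^{-1}f_M$. By Lemma 3.1(b), every finite partial sum of the nonnegative series $\sum_\gamma T(f\circ\gamma^{-1})$ is at most $u$. The full sum is therefore bounded. It is $\Gamma$-invariant, and $L$ maps it to $f_M$ in the sense of distributions. Since $L$ is invertible on $M$, the sum equals $u$.

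This proves (4.1) with convergence in $L^1_{\rm loc}(\Omega\times\Omega)$. Each term is annihilated by $L_x+L_y$ away from its singular set $\{x=\gamma y\}$. These sets are closed, disjoint and locally finite. So (2.5) gives smooth convergence. ∎

Both sides of (4.1) transform in the same way under a conformal change. Thus (4.1) holds for every metric in the class.

**Proof of Theorem C.** In a flat chart, $\overline G=G_N$ by (2.2) and (2.3). Hence

$$A(\pi x)=\sum_{\gamma\ne1}\overline G(x,\gamma x). \tag{4.2}$$

Every term is positive. So $A\ge0$, and $A$ vanishes at a point only if $\Gamma$ is trivial. In that case $\Omega=M$ is both open and compact in $S$, so $M=S$. ∎

**Proof of Theorem B(2).** We prove the "only if" direction. For convex cocompactness in the Riemannian setting, see Izeki [Iz].

Put $\Lambda=S\setminus\Omega$. If $\Lambda$ is empty, then $\Gamma$ is finite and we are done.

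Suppose $\Lambda$ is a single point. Then $\Gamma$ acts freely on $N$ by similarities. A similarity of ratio different from $1$ has a fixed point, so $\Gamma$ preserves $g_N$. Then $M$ has a metric with $R\equiv0$, contrary to $Y(M)>0$.

So assume that $\Lambda$ has at least two points. Let $\mathcal C\subset X$ be the union of the geodesics with both ends in $\Lambda$. For $x=h^{-1}o\in X$, define a function on $\Omega$ by

$$\lambda_x(\zeta)=\lambda(\zeta)\,|h'|(\zeta)=\lambda(\zeta)\,e^{-\beta_\zeta(x)}.$$

Then $\lambda_x^2g=h^*g_0$. It follows that

$$L\lambda_x^a=c_0\lambda_x^{a+2},\qquad\lambda_{\gamma x}\circ\gamma=\lambda_x .$$

If $\lambda_x$ is bounded, Lemma 3.1(a) applied to $\lambda_x^a$ gives $c_0\sup\lambda_x^2\ge\min R$. If it is unbounded, this inequality is trivial. So there is $\kappa>0$ with $\sup_\Omega\lambda_x>\kappa$ for all $x\in X$.

Consequently, for each $x\in X$ there are $\gamma\in\Gamma$ and $\zeta\in F$ with $\lambda_{\gamma x}(\zeta)>\kappa$. Put $C_1=\log(\max_F\lambda/\kappa)$. We have shown that $X=\Gamma\mathcal Z$, where

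$$\mathcal Z=\{x\in X:\ \beta_\zeta(x)\le C_1\text{ for some }\zeta\in F\}.$$

The set $\mathcal Z$ is the union of a compact family of horoballs, and it accumulates at infinity only on $F$. The set $\mathcal C$ accumulates only on $\Lambda$. Since $F\cap\Lambda=\emptyset$, the intersection $\mathcal C\cap\mathcal Z$ is bounded. As $\mathcal C$ is closed and $\Gamma$-invariant, $\mathcal C/\Gamma$ is compact.

Thus $\Gamma o$ and $\mathcal C$ are at finite Hausdorff distance, and so they have the same accumulation set in $S$. Hence $\Lambda(\Gamma)=\Lambda$, $\Omega(\Gamma)=\Omega$, and $\Gamma$ is convex cocompact.

Finally, fix $x\in\Omega$. The function $G_0$ has a positive lower bound, so (3.1) and (M3) give $\overline G(x,\gamma x)\ge c\,e^{-a\,d(o,\gamma o)}$. By (4.2), the Poincaré series converges at the exponent $a$. The Poincaré series of an infinite convex cocompact group diverges at $\delta(\Gamma)$ [Coo, Cor]. Therefore $\delta(\Gamma)<a$. ∎

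As in [SY], uniformization gives topological obstructions.

**Corollary 4.2.** *If $M$ is closed and spherical, $Q\ge6$ and $Y(M)>0$, then $\pi_1(M)$ is word hyperbolic and $\pi_i(M)=0$ for $2\le i\le\frac12\operatorname{rank}H$.*

*Proof.* Convex cocompact groups are word hyperbolic. If $\Lambda$ is empty, then $\widetilde M=S$ and the second claim is clear. Otherwise the Carnot–Carathéodory Hausdorff dimension of $\Lambda$ is $\delta(\Gamma)$ [Cor]. So its Euclidean Hausdorff dimension is less than $a$.

Let $d=\dim S$. In all three geometries, $d-a=\frac12\operatorname{rank}H+1$. Given a smooth map $S^i\to\Omega$, take Euclidean stereographic coordinates from a point of $\Omega$ outside its image. Extend the map smoothly to $\phi:D^{i+1}\to\mathbb R^d$. The set

$$\{\zeta-\phi(y):\ \zeta\in\Lambda,\ y\in D^{i+1}\}$$

has Hausdorff dimension less than $a+i+1\le d$. So arbitrarily small translates of $\phi$ miss $\Lambda$. Hence $\pi_i(M)=\pi_i(\Omega)=0$. ∎

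## 5. The Yamabe problem

That positive mass implies the strict inequality is Schoen's idea [Sc]. We carry it out in the dual, Hardy–Littlewood–Sobolev form (compare [HZ]).

**Proposition 5.1.** *Let $M$ be closed and spherical, with $Q\ge6$, and not equivalent to $S$. Then $Y(M)<Y(S)$.*

*Proof.* We may assume that $Y(M)>0$, so $M=\Omega/\Gamma$ with $\Gamma\ne1$. Choose Cayley coordinates with $0\in\Omega$, and a small gauge ball $B$ about $0$ whose closure embeds in $M$. Choose the metric so that $g=g_N$ on $B$. Keeping two terms of (4.1), we find $A_0>0$ with

$$G_M\ge G_N+A_0\quad\text{on }B\times B. \tag{5.1}$$

Let $\psi_\varepsilon(z)=\varepsilon^{-a}\rho(\sigma_{1/\varepsilon}z)^a$. From $L_01=c_0$, (2.3) and scaling,

$$\int_NG_N(z,w)\,\psi_\varepsilon(w)^p\,dV_N(w)=\frac{\psi_\varepsilon(z)}{c_0},\qquad\int_N\psi_\varepsilon^{p+1}\,dV_N=V. \tag{5.2}$$

Take $\chi\in C_c^\infty(B)$ with $0\le\chi\le1$ and $\chi=1$ near $0$. Put $f=\chi\psi_\varepsilon^p$. By (M2), for small $\varepsilon$,

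$$\int_N(1-\chi)\psi_\varepsilon^{p+1}\le C\varepsilon^Q,\qquad\int_Nf\ge c\,\varepsilon^{a}.$$

Write $f=\psi_\varepsilon^p-(1-\chi)\psi_\varepsilon^p$. Using (5.2) and $G_N>0$, we obtain

$$\iint G_N(z,w)f(z)f(w)\ge\frac V{c_0}-\frac2{c_0}\int_N(1-\chi)\psi_\varepsilon^{p+1}.$$

Together with (5.1), this gives

$$I:=\iint G_M(x,y)f(x)f(y)\ge\frac V{c_0}-C\varepsilon^Q+c^2A_0\,\varepsilon^{Q-2}>\frac V{c_0}$$

for small $\varepsilon$.

Let $u=L^{-1}f\in C^\infty(M)$. By Hölder's inequality and (5.2),

$$E(u)=I=\int_Mfu\,dV\le V^{p/(p+1)}\|u\|_{2^*}.$$

Since $2p/(p+1)=1+2/Q$, we conclude from (M5) that

$$Y(M)\le\frac{E(u)}{\|u\|_{2^*}^2}\le\frac{V^{1+2/Q}}{I}<c_0V^{2/Q}=Y(S).\qquad∎$$

**Proof of Theorem A.** If $M$ is equivalent to $S$, the result is (M5). Otherwise $Y(M)<Y(S)$. This is Proposition 5.1 when $M$ is spherical. When $M$ is not spherical, it is the theorem of [IP] in the qc case and of [JL3] in the CR case.

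The strict inequality gives a smooth positive minimizer, by [W2] in the qc case and [JL1] in the CR case. To cover the octonionic case, we recall the standard argument for a spherical manifold.

Choose smooth $\chi_i$ supported in conformal charts, with $\sum\chi_i^2=1$. The sharp inequality on $S$ applies to each $\chi_iu$, so

$$Y(S)\|u\|_{2^*}^2\le Y(S)\sum_i\|\chi_iu\|_{2^*}^2\le\sum_iE(\chi_iu)\le E(u)+C\|u\|_2^2. \tag{5.3}$$

Let $u_j\ge0$ be a minimizing sequence with $\|u_j\|_{2^*}=1$. A subsequence converges to some $u$ weakly in the horizontal Sobolev space, strongly in $L^2$, and almost everywhere. Put $t=\|u\|_{2^*}^{2^*}\in[0,1]$. By the Brezis–Lieb lemma [BL], $\|u_j-u\|_{2^*}^{2^*}\to1-t$. Applying (5.3) to $u_j-u$ gives

$$Y(M)=E(u)+\lim E(u_j-u)\ge Y(M)\,t^{2/2^*}+Y(S)\,(1-t)^{2/2^*}.$$

Since $Y(S)>\max(Y(M),0)$, this forces $t=1$. So $u$ is a minimizer, and a nonnegative weak solution of $Lu=Y(M)u^p$.

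Regularity is a local question on $N$, and is proved as in [JL1]. The Brezis–Kato iteration gives $u\in L^r$ for all finite $r$. Folland's estimates [F] then give Hölder continuity of $u$ and of its horizontal derivatives up to order two. The strong maximum principle gives $u>0$, and bootstrapping gives smoothness. ∎

## 6. The restriction $Q\ge6$

Theorem A is false for three-dimensional CR manifolds. Cheng, Malchiodi and Yang [CMY2] showed that Rossi spheres close to the standard sphere have $Y=Y(S^3)$ and no minimizer.

Theorem B(1) is also false there. Let $\Gamma$ be a torsion-free cocompact lattice in $SO_0(2,1)\subset PU(2,1)$. Its limit set is an unknotted circle, and $\delta(\Gamma)=1=a$. Hence $Y(\Omega(\Gamma)/\Gamma)=0$ by [Na, W1]. The developing map is the universal covering of the solid torus $\Omega(\Gamma)$, which is not injective.

Our method does not decide whether Theorems B(2) and C hold for all spherical CR three-manifolds. For a positive mass theorem in that dimension, assuming a nonnegative CR Paneitz operator, see [CMY1].
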